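\documentclass{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Setup}[theorem]{Setup}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\O}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathfrak m}
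\newcommand{\tf}{[\tfrac1p]}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\HTlog}{\mathrm{HTlog}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\sHiggs}{\mathscr H\mathit{iggs}}
\newcommand{\sBun}{\mathrm v\mathscr B\mathit{un}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[The radius of the small $p$-adic Simpson correspondence]{The radius of the small $p$-adic Simpson correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a rigid space with liftable good reduction, Ansch\"utz, Heuer and Le Bras identified the moduli stacks of Higgs bundles and of v-vector bundles over the open polydisc of radius $|p|^{1/(p-1)}$ in the Hitchin base. We enlarge this radius to $1$ for any smooth proper variety over a number field, in any given rank and at all but finitely many primes, and we show that the isomorphism cannot be continued further along any ray. For curves with arbitrary reduction and for abelian schemes, the optimal radius is $1$ for every prime and every rank. In general, exceptional primes are unavoidable: for each $p$, no radius larger than $|p|^{1/(p-1)}$ works for all smooth projective schemes over $W(\overline{\mathbb F}_p)$.
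\end{abstract}

\maketitle

\section{Introduction}

\subsection{The small $p$-adic Simpson correspondence}
Let $K$ be a perfectoid field over $\Q_p$ containing all $p$-power roots of unity, and set $\rho:=\zeta_p-1$. Let $X$ be a smooth proper $p$-adic formal scheme over $\O_K$ with generic fibre $\X$. For $n\geq1$, Heuer \cite{He3} has defined v-stacks $\sHiggs_n$ and $\sBun_n$, which send an affinoid perfectoid space $S$ over $K$ to the groupoids of Higgs bundles and of v-vector bundles of rank $n$ on $\X\times S$. Both have a Hitchin morphism to the affine space
\[
\cA_n=\bigoplus_{k=1}^n\Lambda_k\otimes_{\O_K}\mathbb G_a,\qquad \Lambda_k:=H^0\big(X,\Sym^k(\Omega_X\{-1\})\big).
\]
Scaling of Higgs fields induces the action $t\cdot(b_k)_k=(t^kb_k)_k$ on $\cA_n$. For $z\in K^\times$, the \emph{open polydisc of radius $|z|$} is the subspace $\cA_n^{<z}\subseteq\cA_n$ given by
\[
\cA_n^{<z}(R,R^+)=\bigoplus_{k=1}^n z^k\Lambda_k\otimes_{\O_K}R^{\circ\circ}.
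\]
We write $\sHiggs_n^{<z}$ and $\sBun_n^{<z}$ for its preimages. For example, $\sHiggs_n^{<1}$ is the locus where the Higgs field is topologically nilpotent.

The main theorem of Ansch\"utz--Heuer--Le Bras \cite[Thm~1.1]{AHLB2} attaches to every lift of $X$ to $A_2=A_{\inf}/\xi^2$ an isomorphism $\sHiggs_n^{<\rho}\cong\sBun_n^{<\rho}$. Over the whole Hitchin base, the two stacks differ already in rank one \cite{He2}. This article asks how far the isomorphism extends.

We say that the stacks are \emph{isomorphic over} a sub-v-sheaf $\mathcal N\subseteq\cA_n$ if their restrictions are equivalent as v-stacks over $\mathcal N$. Nothing else is required of the equivalence. We call $\mathcal N$ \emph{balanced} if it is stable under scaling by the closed unit disc $\D$.

\subsection{The exact domain at almost all primes}
For a variety over a number field, we find the largest balanced domain at almost all primes. The factor $\rho$ turns out to be unnecessary.

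\begin{theorem}\label{t:global}
Let $F$ be a number field, let $Y$ be a smooth proper scheme over $\O_F[1/N]$ for some $N\geq 1$, and let $n\geq1$. For all but finitely many primes $p$, the following hold for every embedding $F\to K$, where $X$ is the $p$-adic completion of $Y_{\O_K}$.
\begin{enumerate}
\item There is an isomorphism of v-stacks $\sHiggs_n^{<1}\cong\sBun_n^{<1}$ over $\cA_n^{<1}$.
\item If the stacks are isomorphic over a balanced $\mathcal N\subseteq\cA_n$, then $\sHiggs_n|_{\mathcal N}\subseteq\sHiggs_n^{<1}$.
\end{enumerate}
\end{theorem}

There is no restriction on the dimension of $Y$. We prove the theorem over any finitely generated base in \S\ref{s:applications}.

\subsection{The radius at a given prime}
Theorem~\ref{t:global} follows from two results about a fixed prime. In these we also allow $X$ to be strictly semistable, with $\Omega_X$ the sheaf of logarithmic differentials (see Setup~\ref{setup}). Set $\cT:=\Omega_X^\vee\{1\}$.

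\begin{definition}\label{d:spectral}
Let $P:=\Sym_{\O_K}(\bigoplus_{k=1}^n\Lambda_k^\vee)$. We grade $P\otimes_{\O_K}\Sym\cT$ by placing $\Lambda_k^\vee$ in degree $k$ and $\cT$ in degree $1$. Let $\lambda\in\cT\otimes\cT^\vee$ and $a_k\in\Lambda_k^\vee\otimes\Sym^k\cT^\vee$ be the tautological sections. The \emph{spectral algebra} $\cZ^{(n)}$ is the graded quotient of $P\otimes\Sym\cT$ by the coefficients of
\[
\lambda^n+a_1\lambda^{n-1}+\dots+a_n\in(P\otimes\Sym\cT)\otimes_{\O_X}\Sym^n\cT^\vee.
\]
\end{definition}

This is the algebra of functions on the usual Cayley--Hamilton spectral cover, cf.\ \cite{CN}. The first result bounds the loss of radius by the torsion in its second cohomology.

\begin{theorem}\label{t:existence}
Let $X$ be as in Setup~\ref{setup}, and let $\cZ=\bigoplus_m\cZ_m$ be either $\cZ^{(n)}$ or $\Sym\cT$. Let $\varepsilon\in\O_K$ annihilate the torsion submodule of $H^2(X,\cZ_m)$ for all $m\geq1$, and set $\tau:=v(\varepsilon)\in[0,\infty]$. Let $0\neq z\in\O_K$. Assume that either
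\begin{enumerate}[(a)]
\item $v(z)\geq\frac{p}{p-1}\tau$, or
\item $X$ is smooth and lifts to $A_2$, and $v(z)\geq\frac{1}{p-1}\min(\tau,1)$.
\end{enumerate}
Then $\sHiggs_n$ and $\sBun_n$ are isomorphic over $\cA_n^{<z}$. In particular, if the $H^2(X,\cZ_m)$ are torsion-free, then the stacks are isomorphic over $\cA_n^{<1}$.
\end{theorem}

The radius of \cite{AHLB2} is the worst case $\tau\geq1$ of (b). The second result says that radius $1$ is a barrier in every direction.

\begin{theorem}\label{t:boundary}
Let $X$ be as in Setup~\ref{setup} and assume $p>n$. If the stacks are isomorphic over a balanced $\mathcal N\subseteq\cA_n$, then $\sHiggs_n|_{\mathcal N}\subseteq\sHiggs_n^{<1}$.
\end{theorem}

In two basic cases, our methods give the optimal radius without any condition on $p$ or $n$.

\begin{corollary}\label{c:curves}
Let $X$ be a strictly semistable model of any smooth proper curve of genus $\geq1$ over $\mathbb C_p$, or a non-zero formal abelian scheme over $\O_K$. Then $\sHiggs_n$ and $\sBun_n$ are isomorphic over $\cA_n^{<z}$ if and only if $|z|\leq1$.
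\end{corollary}

One might now hope that radius $1$ is attained for every liftable $X$. This fails at every prime, and by as much as \cite{AHLB2} permits.

\begin{theorem}\label{t:sharp}
Let $p$ be any prime and let $0\neq z\in\O_{\mathbb C_p}$ with $v(z)<\frac1{p-1}$. Then there are a smooth projective scheme over $W(\overline{\mathbb F}_p)$ and an $n\geq1$ such that, for the base change to $\O_{\mathbb C_p}$, the stacks $\sHiggs_n$ and $\sBun_n$ are not isomorphic over $\cA_n^{<z}$.
\end{theorem}

We point out three limitations. The isomorphism of Theorem~\ref{t:existence} depends on choices, and we do not claim that it respects tensor products or pullbacks. The exceptional set in Theorem~\ref{t:global} depends on $n$ as well as on $Y$. Finally, for $p\leq n$ we do not determine the largest balanced domain.

\subsection{Relation to other works}
\begin{enumerate}[label=\arabic*.,leftmargin=*]
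\item The small correspondence is due to Faltings \cite{Fal} and was developed by Abbes--Gros and Tsuji \cite{AGT}. The isomorphism of stacks in \cite{AHLB2} has been extended to liftable semistable $X$ by Sheng--Wang \cite{SW}, and to $\mathbb B_{\mathrm{dR}}^+$-coefficients in \cite{LMNQW}. These works do not assume properness, but they all keep the factor $\rho$. Radius $1$ was known in the local setting, in the presence of a toric chart \cite[Cor.~6.30]{AHLB1}, \cite[\S3.2]{AHLB2}. The factor $\rho$ arises from the exponentials used for gluing. We glue with other power series, which have integral coefficients.

\item The $2$-cocycle which obstructs this gluing plays the role of the gerbe on the formal cotangent bundle that is dual to the Hodge--Tate gerbe. See \cite{Bha} for this point of view and for the Simpson gerbe of Bhatt--Zhang. We work with explicit cocycles and do not need a comparison. In characteristic $p$, the analogous gerbe is the Azumaya algebra of differential operators \cite{BMR}. Its splitting on the formal neighbourhood of the zero section for abelian varieties \cite[\S4]{OV}, \cite{Hao} is a counterpart of Corollary~\ref{c:curves}, and its generic non-triviality is the model for Lemma~\ref{l:norm}.

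\item The idea of passing from Higgs bundles to v-vector bundles by twisting with a rank one object on the spectral cover is taken from Heuer \cite{He4} and Heuer--Xu \cite{HX}. For curves, \cite{HX} shows that the twist is non-trivial over the regular locus of $\cA_n$, and trivial on a disc where an exponential converges \cite[\S1.6]{HX}.

\item In \cite[\S1.4]{AHLB2}, supersingular elliptic curves are given as evidence that the factor $\rho$ is optimal. That discussion concerns splittings of an exact sequence of Picard groups. By Corollary~\ref{c:curves}, such curves do not obstruct an isomorphism of stacks, and Theorem~\ref{t:sharp} provides varieties which do. Like Petrov's examples of non-decomposable de Rham complexes \cite{Pet}, they are built from finite groups acting on abelian schemes.
\end{enumerate}

\subsection*{Notations}
\begin{enumerate}[leftmargin=*]
\item The valuation $v$ is normalised by $v(p)=1$, and $\m$ is the maximal ideal of the valuation ring of the base field.
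\item We fix a compatible system $(\zeta_{p^m})_m$ of roots of unity and use it to trivialise Tate twists. Since $\O_K(1)=\rho\,\O_K\{1\}$, this identifies $\Omega_X\{-1\}=\rho\,\Omega_X$ and $\cT=\rho^{-1}\Omega_X^\vee$.
\item For formal schemes $U,Y,\dots$, the generic fibres are $\cU,\Y,\dots$ and the special fibres are $\overline U,\overline Y,\dots$.
\item For a graded algebra $\bigoplus_m\cZ_m$ we set $F^m:=\prod_{k\geq m}\cZ_k$. For $z\in\O_K$, we denote by $[z]$ the ring endomorphism of $F^0$ which is multiplication by $z^m$ in degree $m$.
\end{enumerate}

\section{Recollections on canonical Higgs fields and toric towers}

\subsection{The canonical Higgs field}
Let $Y$ be a smoothoid space over $K$ in the sense of \cite[\S2]{He3}. We only need spaces that are \'etale over the product of a smooth rigid space with a perfectoid space. Let $\nu\colon Y_v\to Y_{\text{\'et}}$ be the projection. Then $\Omega_Y:=R^1\nu_*\O$ is the pullback of the sheaf of differentials of the rigid factor.

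The \emph{Kummer tower} of units $T_1,\dots,T_r$ on $Y$ is the $\Z_p^r$-torsor $Y_\infty\to Y$ of their $p$-power roots. The cocycle $a\mapsto a_j$ on $\Z_p^r$ has class $\dlog T_j$ in $\Omega_Y$, see \cite[Lemma~3.24]{Sch}. Let $V$ be a v-vector bundle on $Y$ and let $u\colon\Z_p^r\to\Aut(V)$ be a continuous homomorphism. We denote by $V^u$ the v-vector bundle obtained by descending $V|_{Y_\infty}$, where the action of $a\in\Z_p^r$ is multiplied by $u(a)$.

\begin{theorem}[{\cite[Lemma~6.4, Thm~6.5]{He3}, \cite[Thm~3.2.1]{HX}, after \cite{Fal,RC}}]\label{t:local}\leavevmode
\begin{enumerate}
\item Let $Y$ be affinoid with a toric chart $T_1,\dots,T_d$. Then the Kummer tower is affinoid perfectoid, and $H^1_v(Y,\O)=\Omega_Y(Y)$ is free on the $\dlog T_j$. The functor
\[
\textstyle\LS\colon(E,\sum_j\theta_j\dlog T_j)\mapsto(\nu^*E)^u,\qquad u(a)=\exp(\sum_ja_j\theta_j),
\]
is an equivalence from Faltings-small Higgs bundles to Faltings-small v-vector bundles. Every Higgs bundle and every v-vector bundle becomes Faltings-small after \'etale localisation, for the charts induced by passing to finite levels of the tower.
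\item Every v-vector bundle $V$ on a smoothoid space $Y$ has a Higgs field $\theta_V\colon V\to V\otimes\Omega_Y$, functorial in $V$ and $Y$, which for $V=\LS(E,\theta)$ is induced by $\theta$.
\end{enumerate}
\end{theorem}

Here Faltings-small means trivial modulo a power of $p$ that depends on the chart. It follows from the theorem that $\theta_V$ is compatible with tensor products and determinants, and that $\theta_V=0$ if and only if $V$ comes from an \'etale vector bundle. The Hitchin morphism of $\sBun_n$ is the characteristic polynomial of $\theta_V$, see \cite[\S3.2]{AHLB2}. We need the effect of twisting along an arbitrary Kummer tower.

\begin{lemma}\label{l:twist}
Let $T_1,\dots,T_r$ be units on $Y$, and assume that $u(a)=\exp(\sum_ja_j\vartheta_j)$ for $a$ close to $0$, where $\vartheta_j\in\End(V)$. Then $\theta_{V^u}$ is induced by $\theta_V+\sum_j\vartheta_j\dlog T_j$.
\end{lemma}

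\begin{proof}
By twisting in $r$ steps we may assume $r=1$, and we write $T$ and $\vartheta$. The statement is \'etale-local, so let $T_1',\dots,T_d'$ be a toric chart of $Y$ and write $\dlog T=\sum f_j\dlog T_j'$. The Kummer tower $Y_\infty$ of $(T,T'_1,\dots,T'_d)$ is affinoid perfectoid. The cocycle $\gamma=(a,a_1',\dots,a_d')\mapsto a-\sum f_ja_j'$ has trivial class in $H^1_v(Y,\O)$. It is therefore of the form $\gamma h-h$ for some $h\in\O(Y_\infty)$.

Functions from finite levels are dense in $\O(Y_\infty)$. After replacing $Y$ by a high finite level and subtracting such a function from $h$, we may thus assume that $\exp(h\vartheta)$ and $u'(a'):=\exp(\sum a_j'f_j\vartheta)$ converge, and that $u(a)=\exp(a\vartheta)$. Then $\exp(h\vartheta)$ is an isomorphism $V^u\cong V^{u'}$, where the second twist is along the tower of the toric chart.

After further localisation we have $V=\LS(E,\theta)$. By full faithfulness, $\vartheta$ comes from an endomorphism of $(E,\theta)$, and we may assume that $\theta+\vartheta\dlog T$ is Faltings-small as well. Then $V^{u'}=\LS(E,\theta+\vartheta\dlog T)$ by definition.
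\end{proof}

\subsection{Integral cohomology of toric towers}

\begin{Setup}\label{setup}
Let $K$ be as in the introduction. Let $X$ be a proper $p$-adic formal scheme over $\O_K$ which is covered by affine opens $U=\Spf R$ admitting a \emph{chart}, that is, an \'etale map to
\[
\Spf\O_K\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle\quad\text{or}\quad\Spf\O_K\langle T_0,\dots,T_r,T_{r+1}^{\pm1},\dots,T_d^{\pm1}\rangle/(T_0\cdots T_r-p^q),
\]
with $q\in\Q_{>0}$. If $X$ is not smooth, we assume as in \cite{CK} that $K$ is the completed algebraic closure of $W(\kappa)\tf$ for an algebraically closed field $\kappa$, for example $K=\mathbb C_p$. We denote by $\Omega_X$ the sheaf of logarithmic differentials. On $U$ it is free on $\dlog T_1,\dots,\dlog T_d$.
\end{Setup}

Given a chart of $U$, let $\cU_\infty\to\cU$ be the Kummer tower of $T_1,\dots,T_d$, with group $\Delta=\Z_p^d$. It is affinoid perfectoid. Set $R_\infty:=\O^+(\cU_\infty)$, so that $R_\infty^\Delta=R$. By \cite[Prop.~8.9]{BMS} and \cite[Prop.~3.8]{CK}, the module $H^1_\cts(\Delta,R_\infty)$ is the direct sum of $\Hom(\Delta,R)$ and a module killed by $\rho$, and it has no non-zero element killed by $\m$.

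Given a second chart of $U$, with tower $\cU'_\infty$ and group $\Delta'$, we set
\[
\Gamma:=\Delta\times\Delta',\qquad\widetilde R:=\O^+(\cU_\infty\times_\cU\cU_\infty').
\]

\begin{lemma}\label{l:torsion}
The torsion submodule of $H^1_\cts(\Gamma,\widetilde R)$ is killed by $\rho$.
\end{lemma}

\begin{proof}
In the inflation-restriction sequence
\[
0\to H^1_\cts(\Delta,R_\infty)\to H^1_\cts(\Gamma,\widetilde R)\to H^1_\cts(\Delta',\widetilde R),
\]
the last term embeds into $H^1_v(\cU_\infty,\O^+)$, so it is killed by $\m$. If $x$ is a torsion class, then $\m x$ therefore consists of torsion elements of the first term, and hence $\rho\m x=0$. Thus $\rho x$ lies in the first term and is killed by $\m$, so it vanishes.
\end{proof}

\section{Construction of the isomorphism}\label{s:existence}

In this section we prove Theorem~\ref{t:existence}.

\subsection{Changing the chart}
Given a chart of $U=\Spf R$, let $\partial_1,\dots,\partial_d$ be the basis of $\cT(U)$ dual to the $\rho\dlog T_j$, and let
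\[
\textstyle D\colon\Delta\to\rho\,\cT(U),\qquad a\mapsto\rho\sum_ja_j\partial_j.
\]
The class of $D$ in $H^1_v(\cU,\cT\otimes\O)=(\cT\otimes\Omega_\X)(\cU)$ is the identity tensor. Since $\rho^k/k!\in\rho\,\O_K$ for all $k\geq1$, the power series $\exp(D(a))$ in the variables $\partial_j$ has integral coefficients and is congruent to $1$ modulo $\rho$.

Let $D'$ be the homomorphism attached to a second chart. We regard $D$ and $D'$ as homomorphisms on $\Gamma$, and we form $F^m$ for the graded algebra $\widetilde R\otimes_R\Sym\cT(U)$.

\begin{proposition}\label{p:change}
\begin{enumerate}
\item There is $h\in\widetilde R\otimes_R\cT(U)$ with $\gamma h-h=(D-D')(\gamma)$ for all $\gamma\in\Gamma$.
\item For any such $h$, there is $\phi\in1+F^1$ with $\phi\equiv\sum_{k<p}h^k/k!\bmod F^p$ such that
\[
\gamma(\phi)/\phi=\exp\big((D-D')(\gamma)\big)\quad\text{for all }\gamma\in\Gamma.
\]
\end{enumerate}
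\end{proposition}

The equation in (2) has the obvious solution $\exp(h)$, which has denominators. The content of (2) is that it also has an integral solution.

\begin{proof}
(1) The integral cocycle $\rho^{-1}(D-D')$ has trivial class in $H^1_v(\cU,\cT\otimes\O)$. By the Cartan--Leray sequence, it is a coboundary after inverting $p$. Now apply Lemma~\ref{l:torsion}.

(2) We construct $\phi_m\in1+F^1$ for $m\geq p$ such that $\phi_{m+1}\equiv\phi_m\bmod F^m$ and such that the continuous cocycle
\[
c_m(\gamma):=\exp\big((D-D')(\gamma)\big)\cdot\phi_m/\gamma(\phi_m)
\]
takes values in $1+\rho F^m$. Then $\phi:=\lim\phi_m$ is as required.

Set $\phi_p:=\sum_{k<p}h^k/k!$. Then $c_p\equiv1\bmod F^p$. As $h$ is invariant modulo $\rho$, we also have $c_p\equiv1\bmod\rho$. Hence $c_p$ has values in $1+\rho F^p$.

Given $\phi_m$, write the degree $m$ part of $c_m$ as $\rho a$. Then $a$ is a continuous cocycle with values in $\widetilde R\otimes\Sym^m\cT(U)$. After inverting $p$ in each degree, we have
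\[
\log c_m(\gamma)=(\gamma-1)(h-\log\phi_m).
\]
The degree $m$ part of this identity shows that the class of $a$ is torsion. By Lemma~\ref{l:torsion}, there is $y\in\widetilde R\otimes\Sym^m\cT(U)$ with $\rho a(\gamma)=\gamma y-y$. For $\phi_{m+1}:=\phi_m(1+y)$ we obtain
\[
c_{m+1}(\gamma)=c_m(\gamma)\Big(1+\frac{\rho a(\gamma)}{1+y}\Big)^{-1}\in1+\rho F^{m+1}.\qedhere
\]
\end{proof}

\subsection{The obstruction to gluing}
Fix a finite ordered cover of $X$ by affine opens $U_i$ with charts. Let $\cU_{i,\infty}$ and $D_i$ be as above. Since $X$ is separated, the \v Cech complex of this cover computes coherent cohomology. We write $\delta$ for its differential.

For $i<j$, choose $h_{ij}$ and $\phi_{ij}$ as in Proposition~\ref{p:change} for the cocycle $D_i-D_j$ on $U_{ij}$. On the fibre product of the three towers over $\cU_{ijl}$, the elements
\[
o_{ijl}:=h_{ij}+h_{jl}-h_{il},\qquad g_{ijl}:=\phi_{ij}\phi_{jl}\phi_{il}^{-1}
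\]
are Galois invariant. Thus $o$ and $g$ are \v Cech $2$-cocycles on $X$, with values in $\cT$ and in $1+\prod_{m\geq1}\Sym^m\cT$ respectively.

\begin{lemma}\label{l:rational}
\begin{enumerate}
\item For every $m\geq1$, the degree $m$ part of $\log g$ is a coboundary with values in $\Sym^m\cT\tf$.
\item If $X$ is smooth and lifts to $A_2$, we can choose the $h_{ij}$ such that $o=0$. Then $g\equiv1\bmod F^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The element $\ell_{ij}:=\log\phi_{ij}-h_{ij}$ is Galois invariant, so it lies in $\prod_m(\Sym^m\cT(U_{ij})\tf)$. We have $\log g=o+\delta\ell$. It therefore suffices to see that $o$ vanishes in $H^2(X,\cT)\tf$, and for this we may assume that $K$ is algebraically closed.

Being smooth and proper, $\X$ lifts to $B_{\mathrm{dR}}^+/\xi^2$, and so $\tau_{\leq1}R\nu_*\O\cong\O_\X\oplus\Omega_\X[-1]$, see \cite[\S7]{Guo}. By the projection formula, there is a $\cT\otimes\O$-torsor on $\X_v$ whose class in $H^0(\X,\cT\otimes\Omega_\X)$ is the identity. On $\cU_i$ it has the same class as $D_i$, so it has a section $x_i$ over $\cU_{i,\infty}$ with $\gamma x_i-x_i=D_i(\gamma)$. The elements $h_{ij}-(x_i-x_j)$ lie in $\cT(U_{ij})\tf$, and their coboundary is $o$.

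(2) We use the Higgs--Tate torsor of a lift $\widetilde X$, as in \cite[II.10]{AGT}. For an affinoid perfectoid $\Spa(B,B^+)\to\cU_i$, the $A_2$-morphisms $\Spf(A_{\inf}(B^+)/\xi^2)\to\widetilde X$ lifting $\Spf B^+\to X$ form a torsor under $B^+\otimes\cT(U_i)$. Lift the chart of $U_i$ to coordinates $\widetilde T_j$ on $\widetilde X$, and let $x_i$ be the section over $\cU_{i,\infty}$ given by $\widetilde T_j\mapsto[T_j^\flat]$.

An element $a\in\Delta$ multiplies $[T_j^\flat]$ by $[\epsilon]^{a_j}\equiv1+a_j([\epsilon]-1)\bmod\xi^2$, where $\epsilon=(\zeta_{p^m})_m$. The class of $[\epsilon]-1$ in $\O_K\{1\}$ is our generator of $\Z_p(1)$. Hence $\gamma x_i-x_i=D_i(\gamma)$, and we can take $h_{ij}:=x_i-x_j$. The last assertion follows from $\phi_{ij}\equiv\exp(h_{ij})\bmod F^p$.
\end{proof}

From now on, let $\cZ$, $\varepsilon$ and $\tau$ be as in Theorem~\ref{t:existence}. We form $F^m$ for $\cZ$, and we keep the same names for images under $\Sym\cT\to\cZ$.

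\begin{lemma}\label{l:kill}
Let $m_0\in\{1,p\}$ and assume that $g\equiv1\bmod F^{m_0}$. Let $0\neq z\in\O_K$ with $v(z)\geq\frac{p}{p-1}\cdot\frac{\tau}{m_0}$. Then $[z]g=\delta\psi$ for a $1$-cochain $\psi$ with values in $1+F^1$.
\end{lemma}

\begin{proof}
Set $m_s:=p^sm_0$. The value group of $K$ is $p$-divisible, so there are $z_s\in\O_K$ with $v(z_s)=\tau/m_s$. Starting from $g_0:=g$, we construct $2$-cocycles $g_s$ and $1$-cochains $\psi_s$, both with values in $1+F^{m_s}$, such that
\[
[z_s]g_s=g_{s+1}\cdot\delta\psi_s.
\]
Assume that $g_s$ has been constructed. By Lemma~\ref{l:rational}(1) and the previous steps, each homogeneous part of $\log g_s$ is a coboundary after inverting $p$.

The ideal $J:=F^{m_s}/F^{m_{s+1}}$ satisfies $J^p=0$. The logarithm and exponential, truncated before their $p$-th terms, are therefore inverse group isomorphisms between $1+J$ and $J$. They identify $g_s\bmod F^{m_{s+1}}$ with a tuple of cocycles $c_k$ with values in $\cZ_k$, for $m_s\leq k<m_{s+1}$. The class of each $c_k$ is torsion, and $\varepsilon$ divides $z_s^k$. Hence $z_s^kc_k$ is a coboundary. It follows that $[z_s]g_s$ is a coboundary modulo $F^{m_{s+1}}$, which gives $\psi_s$ and $g_{s+1}$.

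We have $\sum_sv(z_s)\leq v(z)$, so $w_s:=z/(z_0\cdots z_s)\in\O_K$. By induction,
\[
\textstyle[z]g=[w_s]g_{s+1}\cdot\delta\big(\prod_{t\leq s}[w_t]\psi_t\big).
\]
The product $\psi:=\prod_{t\geq0}[w_t]\psi_t$ is finite modulo each $F^m$, and it satisfies $[z]g=\delta\psi$.
\end{proof}

Let $\cG$ be the sheaf of abelian groups on $\X_v$ associated to the presheaf
\[
Y\mapsto1+\prod_{m\geq1}\cZ_m(U)\otimes_{\O(U)}\O^+(Y).
\]
Here $Y$ runs through the affinoid perfectoid spaces over $\X$ that map to the generic fibre of some affine open $U\subseteq X$. The value does not depend on $U$, since the $\cZ_m$ are coherent.

\begin{proposition}\label{p:torsor}
Assume (a) or (b) in Theorem~\ref{t:existence}. Then there is a $\cG$-torsor $\cL$ on $\X_v$ with sections $e_i\in\cL(\cU_{i,\infty})$ such that $\gamma e_i=\exp(zD_i(\gamma))\,e_i$.
\end{proposition}

\begin{proof}
The cocycle $\exp(zD_i)$ defines a $\cG$-torsor $\cL_i$ on $\cU_i$ with such a section $e_i$. The rule $e_i\mapsto([z]\phi_{ij})e_j$ defines an isomorphism $\cL_i\cong\cL_j$ over $\cU_{ij}$. These isomorphisms satisfy the cocycle condition up to $[z]g$.

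In case (a), apply Lemma~\ref{l:kill} with $m_0=1$. In case (b) with $\tau\leq1$, choose the $h_{ij}$ as in Lemma~\ref{l:rational}(2) and apply it with $m_0=p$. In both cases the $\cL_i$ glue along $([z]\phi_{ij})\psi_{ij}^{-1}$. In case (b) with $\tau>1$, we have $\rho\mid z$. Then $\exp(zh_{ij})$ has integral coefficients, and for $o=0$ the $\cL_i$ glue along these series.
\end{proof}

\subsection{Twisting}

\begin{proof}[Proof of Theorem~\ref{t:existence}]
For an affinoid perfectoid $S$ over $K$, let $\mathscr M(S)$ be the groupoid of pairs $(V,\vartheta)$, where $V$ is a v-vector bundle of rank $n$ on $\X\times S$ and $\vartheta\colon V\to V\otimes\Omega_\X$ is a Higgs field whose characteristic polynomial $b$ lies in $\cA_n^{<z}(S)$. By Theorem~\ref{t:local}, our two stacks are full substacks of $\mathscr M$:
\[
\sHiggs_n^{<z}=\{\theta_V=0\},\qquad\sBun_n^{<z}=\{\theta_V=\vartheta\}.
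\]

Let $(V,\vartheta)\in\mathscr M(S)$. We let $\cT$ act on $V$ through $z^{-1}\vartheta$. If $\cZ=\cZ^{(n)}$, we also let $P$ act through the characteristic polynomial $z^{-1}\cdot b$ of $z^{-1}\vartheta$. By the Cayley--Hamilton theorem, this defines an action of $\cZ$.

We claim that it extends to an action of $\cG$. Let $Y\to\cU_i\times S$ be an affinoid perfectoid space on which $V$ is free. The algebra $\cZ(U_i)$ is generated by the $\partial_j$ and, if $\cZ=\cZ^{(n)}$, by bases of the $\Lambda_k^\vee$. Since $z^{-1}\cdot b\in\cA_n^{<1}(S)$, the latter act by topologically nilpotent scalars. For the same reason, the non-leading coefficients of the characteristic polynomial of $\partial_j$ are topologically nilpotent. So the generators act by finitely many commuting topologically nilpotent matrices. For every $N$, the image of $\cZ_m(U_i)\otimes\O^+(Y)$ thus lies in $p^NM_n(\O^+(Y))$ for $m\gg0$. Hence all series converge, and we obtain a homomorphism
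\[
\cG\to\underline{\Aut}(V)
\]
on $(\X\times S)_v$. It is functorial in $(V,\vartheta)$ and $S$. Its image commutes with $\vartheta$, and also with $\theta_V$ because the canonical Higgs field commutes with all local endomorphisms of $V$.

Now set $V':=V\times^{\cG}\cL$, with the Higgs field $\vartheta'$ induced by $\vartheta$. The pair $(V',\vartheta')$ is v-locally isomorphic to $(V,\vartheta)$, so it is an object of $\mathscr M(S)$ with the same characteristic polynomial. This defines an auto-equivalence of $\mathscr M$ over $\cA_n^{<z}$, whose inverse is twisting by $\cL^{-1}$.

On $\cU_i\times S$, write $\vartheta=\sum_j\vartheta_j\dlog T_j$. Then $\exp(zD_i(a))$ acts on $V$ as $u(a)=\exp(\sum_ja_j\vartheta_j)$, so $e_i$ identifies $V'$ with $V^u$. By Lemma~\ref{l:twist}, the field $\theta_{V'}$ is induced by $\theta_V+\vartheta$. Hence $\theta_V=0$ if and only if $\theta_{V'}=\vartheta'$. The auto-equivalence therefore restricts to an equivalence $\sHiggs_n^{<z}\cong\sBun_n^{<z}$.
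\end{proof}

\section{The obstruction at radius one}\label{s:boundary}

Let $C$ be a complete algebraically closed extension of $K$, with residue field $\kappa$. Any Higgs bundle $(E,\theta)$ on $\X_C$ lies in the family $(E,t\theta)$ over the closed unit disc $\D$. We show that v-vector bundles have no such families once the radius reaches $1$.

\subsection{Line bundles}
Let $Y$ be a smooth affine formal scheme over $\O_C$ with irreducible special fibre. Set $\mathcal K(Y):=\varinjlim\O(Y_0)\tf$, where $Y_0$ runs through the non-empty affine opens of $Y$. Every non-zero element is a constant times a unit of some $\O(Y_0)$. Hence $\mathcal K(Y)$ is a valued field for the Gauss norm. It is henselian, with residue field $\kappa(\overline Y)$ and divisible value group $|C^\times|$. Consequently, any finite extension of degree prime to $p$ is unramified. It is thus of the form $\mathcal K(Y')$, where $Y'$ is finite \'etale over some $Y_0$ and has irreducible special fibre.

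\begin{lemma}\label{l:norm}
Let $T\in\O(Y)^\times$ and $s\in\O(Y)$. Assume that $\kappa(\overline Y)$ has a normalised discrete valuation $w$ such that
\begin{enumerate}
\item $w(\bar s)$ is negative and prime to $p$,
\item $w(\overline T)=0$, and the image of $\overline T$ in the residue field of $w$ is not a $p$-th power.
\end{enumerate}
Then there is no v-line bundle $L$ on $\Y$ with $\theta_L=\rho s\dlog T$.
\end{lemma}

\begin{proof}
The series $\rho^{-1}\log(1+\rho y)$ lies in $\O_C\langle y\rangle$ and reduces to $y-y^p$ modulo $\m$. The equation $\rho^{-1}\log(1+\rho y)=s$ thus defines a finite \'etale cover $Y'\to Y$ of degree $p$. It is Galois, with a generator $\sigma$ that sends $u:=1+\rho y$ to $\zeta_pu$. On special fibres, it is the Artin--Schreier cover $y-y^p=\bar s$. By (1), this cover is irreducible and totally ramified at $w$.

Suppose that $L$ exists. Let $\Y'_\infty\to\Y'$ be the Kummer tower of $T$, and let $\gamma=1\in\Z_p$ be the generator of its group. Let $L_u$ be the twist of $\O$ by $a\mapsto u^a$. Since $\log u=\rho s$, Lemma~\ref{l:twist} shows that $L\otimes L_u^{-1}$ has trivial canonical Higgs field. It is therefore an analytic line bundle on $\Y'$. As $\mathcal K(Y')$ is a field, it becomes trivial after shrinking $Y$. So $L$ has a generator $e$ over $\Y'_\infty$ with $\gamma e=ue$.

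Since $L$ and the tower are defined over $\Y$, the automorphism $\sigma$ acts on $L(\Y'_\infty)$ and commutes with $\gamma$. Hence $\gamma(\sigma e)=\zeta_pu\cdot\sigma e$. It follows that
\[
\sigma e=q\,T^{1/p}e\quad\text{for some }q\in\O(\Y')^\times.
\]
From $\sigma^p=1$ we obtain $T\cdot\prod_{i=0}^{p-1}\sigma^i(q)=1$. Thus $q$ has Gauss norm $1$, and $\overline T^{-1}$ is the norm of $\bar q\in\kappa(\overline{Y'})$. Now $w$ is totally ramified in this field. So $\bar q$ is a unit for the unique extension of $w$, and its norm reduces to a $p$-th power in the residue field of $w$. This contradicts (2).
\end{proof}

\subsection{Families over the closed disc}

\begin{proposition}\label{p:nofamily}
Let $X$ be as in Setup~\ref{setup}, let $p>n$, and let $b\in\cA_n(C)$. Assume that there is a v-vector bundle $V$ of rank $n$ on $\X_C\times\D$ whose fibre at each $t\in\D(C)$ has Hitchin invariant $t\cdot b$. Then $b\in\cA_n^{<1}(C)$.
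\end{proposition}

\begin{proof}
Suppose not. We base change $X$ to $\O_C$. After pulling back along $t\mapsto t_0t$ for a suitable $0\neq t_0\in\O_C$, all $b_k$ are integral and some $b_k$ is non-zero on $\overline X$. The smooth locus is dense in the reduced scheme $\overline X$, so this $b_k$ does not vanish on some tangent vector at a smooth closed point. Choose \'etale coordinates at this point and pull back a line in the direction of the vector. This gives a smooth affine formal curve $U\to X$, with irreducible special fibre and an \'etale coordinate $T\in\O(U)^\times$, on which
\[
b_k=\beta_k\,(\rho\dlog T)^k\quad\text{with }\beta_1,\dots,\beta_n\in\O(U)\text{ not all zero modulo }\m.
\]

We regard $\X\times\D$ as a smooth rigid space, and write $\theta_V=\theta_1+\theta_2\,dt$ with $\theta_1\colon V\to V\otimes\Omega_\X$. By functoriality, the characteristic polynomial of $\theta_1$ is $t\cdot b$. We may assume that $\X$ is connected. Since it is proper, the characteristic polynomial of $\theta_2$ then has coefficients in $\O(\X\times\D)=C\langle t\rangle$.

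The splitting field of a polynomial of degree $n$ has degree prime to $p$. So there are \'etale maps $U'\to U$ and $Q\to\Spf\O_C\langle t\rangle$, of generic degree prime to $p$ and with $U'$ and $Q$ affine with irreducible special fibres, such that:
\begin{itemize}
\item the polynomial $y^n+\beta_1y^{n-1}+\dots+\beta_n$ splits over $\O(U')$, and one of its roots $f$ is a unit;
\item the characteristic polynomial of $\theta_2$ splits over $\O(\mathcal Q)$.
\end{itemize}
After shrinking $U'$ and $Q$, the function $t$ and the differences of distinct roots of either polynomial are invertible on the generic fibres.

Let $Y:=U'\times Q$. The pullback of $V$ to $\Y$ is the direct sum of the simultaneous generalised eigenbundles of $\theta_1$ and $\theta_2$. Choose a non-zero summand on which $\theta_1$ has eigenvalue $tf\rho\dlog T$. Let $m\leq n$ be its rank and let $L'$ be its determinant. Then
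\[
\theta_{L'}=mtf\rho\dlog T+g\,dt\quad\text{for some }g\in\O(\mathcal Q).
\]
For $x\in\cU'(C)$, the restriction of $L'$ to $\{x\}\times\mathcal Q$ has canonical Higgs field $g\,dt$. Dividing $L'$ by the pullback of this restriction, we obtain a v-line bundle $L$ on $\Y$ with $\theta_L=\rho s\dlog T$, where $s:=mtf$.

The degree of $\kappa(\overline Q)$ over $\kappa(t)$ is prime to $p$. Hence there is a place $\infty'$ above $t=\infty$ whose ramification index $e$ is prime to $p$. Let $w$ be the valuation of $\kappa(\overline Y)$ given by the divisor $\overline{U'}\times\{\infty'\}$. As $p\nmid m$, we have $w(\bar s)=-e$. The residue field of $w$ is $\kappa(\overline{U'})$, where $\overline T$ is not a $p$-th power because $d\overline T\neq0$. This contradicts Lemma~\ref{l:norm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:boundary}]
Topological nilpotence of a function on an affinoid perfectoid space can be tested at points of rank one. It thus suffices to consider a Higgs bundle $(E,\theta)$ on some $\X_C$ with Hitchin invariant $b\in\mathcal N(C)$. As $\mathcal N$ is balanced, $t\mapsto(E,t\theta)$ defines a morphism $\D\to\sHiggs_n|_{\mathcal N}$. Composing with the isomorphism gives a morphism $\D\to\sBun_n$ over $t\mapsto t\cdot b$. By v-descent, this is a v-vector bundle on $\X_C\times\D$. Now apply Proposition~\ref{p:nofamily}.
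\end{proof}

\subsection{Applications}\label{s:applications}

\begin{proof}[Proof of Corollary~\ref{c:curves}]
For a curve, $H^2(X,\Sym^m\cT)=0$. For an abelian scheme, $\cT$ is free and $H^2(X,\O)$ is a free $\O_K$-module. So Theorem~\ref{t:existence} gives an isomorphism over $\cA_n^{<1}$.

Suppose that there is an isomorphism over $\cA_n^{<z}$ with $|z|>1$. Choose $\omega\in\Lambda_1\setminus\m\Lambda_1$. The family $(\O,t\omega)\oplus(\O,0)^{n-1}$ over $\D$ is sent to a v-vector bundle on $\X\times\D$. Its determinant has canonical Higgs field $t\omega$ on the fibre at $t$. This contradicts Proposition~\ref{p:nofamily} in rank one.
\end{proof}

Theorem~\ref{t:global} is a special case of the following statement.

\begin{theorem}
Let $A\supseteq\Z$ be a finitely generated domain, let $Y$ be a smooth proper $A$-scheme, and let $n\geq1$. Then there is $0\neq f\in A$ such that, for all $p$, all $K$ and all homomorphisms $A[1/f]\to\O_K$, the completion $X$ of $Y_{\O_K}$ satisfies (1) and (2) of Theorem~\ref{t:global}.
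\end{theorem}

\begin{proof}
We invert non-zero elements of $A$ finitely many times. First we invert $n!$, so that (2) follows from Theorem~\ref{t:boundary}. Next, we arrange that all $H^j(Y,\Sym^k\Omega_{Y/A})$ with $k\leq n$ are free. Their formation then commutes with base change.

Define $P$ and $\cZ$ as in Definition~\ref{d:spectral}, using the tangent sheaf of $Y/A$ for $\cT$. Each element of a local basis of $\cT$ satisfies a monic equation of degree $n$ over $P\otimes\O_Y$. Thus $\cZ$ is a coherent sheaf on $Y\times_A\Spec P$, and each $H^j(Y,\cZ)$ is a finite $P$-module. By generic flatness, we may assume that $\cZ$ and all $H^j(Y,\cZ)$ are flat over $A$. The same then holds for all graded pieces $\cZ_m$ simultaneously. So the $H^j(Y,\cZ_m)$ are finite projective $A$-modules whose formation commutes with arbitrary base change.

The spectral algebra $\cZ^{(n)}$ of $X$ is isomorphic to the pullback of $\cZ$. Base change to $\O_K/p^r$ and passage to the limit give $H^2(X,\cZ^{(n)}_m)\cong H^2(Y,\cZ_m)\otimes_A\O_K$. This is torsion-free, so (1) follows from Theorem~\ref{t:existence}.
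\end{proof}

\section{Exceptional primes}\label{s:sharp}

In this section we prove Theorem~\ref{t:sharp}. Let $W:=W(\overline{\mathbb F}_p)$ and $C:=\mathbb C_p$. Fix $r\geq2$ and set
\[
\beta:=\frac1p+\frac1{p^2}+\dots+\frac1{p^r}.
\]
We construct $X$ and $n$ for which an isomorphism over $\cA_n^{<z}$ forces $v(\rho z)\geq2\beta$. One summand $\beta$ comes from the periods of an abelian scheme, and the other from a finite group action.

\subsection{The variety}
For an abelian scheme $A$ over $W$, set $H:=H^1_{\text{\'et}}(A_C,\Z_p)$ and $\omega_A:=H^0(A_{\O_C},\Omega^1)$. We have $H=\Hom(A[p^\infty]_{\O_C},\mu_{p^\infty})$, and up to sign the Hodge--Tate map $\HT\colon H\to\omega_A$ sends a homomorphism to its derivative at the origin \cite[\S4]{Sch}.

\begin{lemma}\label{l:abelian}
There are a projective abelian scheme $A$ over $W$ and a linear surjection $e\colon\omega_A\to\O_C$ such that $v(e(\HT(\varphi)))\geq\beta$ for all $\varphi\in H$.
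\end{lemma}

\begin{proof}
Let $\Phi$ be the one-dimensional formal group over $W$ of height $h=r+1$ with logarithm $\log_\Phi(x)=\sum_{i\geq0}x^{p^{hi}}/p^i$. By Honda--Tate theory \cite{Tat}, there is an abelian variety over $\overline{\mathbb F}_p$ whose $p$-divisible group is isogenous to the special fibre of $\Phi\times\Phi^\vee$. The two factors have different slopes, so any polarisation pairs them with each other. After an isogeny, the $p$-divisible group is therefore equal to this special fibre, and some polarisation induces a power of $p$ times the standard pairing. By the Serre--Tate theorem and Grothendieck's existence theorem, we obtain a projective abelian scheme $A$ over $W$ with $A[p^\infty]=\Phi\times\Phi^\vee$.

Let $e$ be the restriction of invariant forms to $\Phi$. The restriction of $\varphi\in H$ to $\Phi$ is a power series $\exp(c\log_\Phi(x))\in\O_C[[x]]$, where $c=\pm e(\HT(\varphi))$. Its coefficient of $x^{p^r}$ is $c^{p^r}/(p^r)!$. Since this is integral, $v(c)\geq\beta$.
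\end{proof}

Let $N:=r+4$ and $M:=(\Z/p^N)^2$. Let $G:=M\rtimes\mathrm{GL}(M)$ be the group of affine transformations of $M$. It acts faithfully on the augmentation ideal $I\subseteq\Z[M]$. The coinvariants of $I$ under the translations are
\begin{equation}\label{eq:coinv}
I_M=I/I^2=M,
\end{equation}
equivariantly for $\mathrm{GL}(M)$. The abelian scheme $B:=A\otimes_\Z I$ has an action of $G$, and
\[
H^0(B_{\O_C},\Omega^1)=\Hom(I,\omega_A),\qquad H^1_{\text{\'et}}(B_C,\Z_p)=\Hom(I,H).
\]
By the Godeaux--Serre construction \cite[\S4.2]{Ray}, there is a smooth complete intersection surface $Y$ over $W$ on which $G$ acts freely. Then $(B\times Y)/G$ is smooth and projective over $W$. Let $X$ be its completed base change to $\O_C$, and let $n:=|G|$. We denote by $\pi\colon\cB\times\Y\to\X$ the finite \'etale quotient map of generic fibres over $C$.

\subsection{An equivariant section of the Hodge--Tate logarithm}
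We use the following results of Heuer. Let $\mathbf P$ be the v-Picard sheaf of $\cB$. The canonical Higgs field defines a homomorphism
\[
\HTlog\colon\mathbf P\to H^0(\cB,\Omega^1)\otimes\mathbb G_a,
\]
whose kernel is the usual Picard variety \cite{He1}. The topologically $p$-torsion subsheaf of $\mathbf P$ is the open unit polydisc $\mathbf T=\Hom(I,H)\otimes\widehat{\mathbb G}_m$, on which $\HTlog=\HT\circ\log$, and $\mathbf P/\mathbf T$ has no $p$-torsion \cite[Thms~1.2 and 1.8, \S2]{He2}. In particular, $\mathbf T$ contains the residue polydisc of the origin of the dual abelian variety $\cB^\vee$.

\begin{proposition}\label{p:section}
Let $0\neq z\in\O_C$, and assume that $\sHiggs_n$ and $\sBun_n$ are isomorphic over $\cA_n^{<z}$. Then there is a $G$-equivariant morphism of formal schemes over $\O_C$
\[
\Psi\colon\Hom(I,\omega_A\otimes\widehat{\mathbb G}_a)\to\Hom(I,H\otimes\widehat{\mathbb G}_m)
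\]
which preserves the origin and whose derivative at the origin satisfies $\HT\circ d\Psi=\rho z$.
\end{proposition}

\begin{proof}
Let $\cV$ be the open polydisc whose $C$-points are $\rho z\m\Hom(I,\omega_A)$. Let $\cV^\circ\subseteq\cV$ be the locus where $G$ acts freely. It is the complement of finitely many proper linear subspaces.

\emph{Step 1: a section over $\cV^\circ$.} The Higgs bundles $\pi_*(\O,\omega)$ for $\omega\in\cV$ have characteristic polynomial $\prod_{g\in G}(y-g^*\omega)$. They thus define a morphism $\cV\to\sHiggs_n^{<z}$. The isomorphism turns this into a v-vector bundle $V$ on $\X\times\cV$. For $\omega\in\cV(C)$ we have $V_\omega\cong V_{g^*\omega}$, because the same holds for the Higgs bundles.

Over $\cV^\circ$, the translation invariant forms $g^*\omega$ are pairwise distinct at every point of $\cB\times\Y$. Hence $\pi^*V$ is a direct sum of eigenlines for the $\Omega_{\cB\times\Y}$-component of its canonical Higgs field. Let $L$ be the eigenline for $\omega$. For $\omega\in\cV^\circ(C)$, both $g^*L_\omega$ and $L_{g^*\omega}$ are the $g^*\omega$-eigenline of $\pi^*V_\omega\cong\pi^*V_{g^*\omega}$, so they are isomorphic.

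The line bundle $L$ defines a morphism $\Y\times\cV^\circ\to\mathbf P$. For fixed $\omega$, this maps $\Y$ to a translate of $\cB^\vee$, and it is constant there because $H^1(\Y,\O)=0$. Restricting to a point of $\Y$, we thus obtain a morphism $s\colon\cV^\circ\to\mathbf P$ which satisfies
\[
\HTlog(s(\omega))=\omega,\qquad s(g^*\omega)=g^*s(\omega)\qquad\text{for }\omega\in\cV^\circ(C).
\]

\emph{Step 2: up to translation, $s$ maps to $\mathbf T$.} We write $\mathbf P$ additively. Fix $\omega_0\in\cV^\circ(C)$ and a $C$-linear section $\iota$ of the Hodge--Tate map of $\cB$. For $a\gg0$, the formula $\exp(p^a\iota(\omega-\omega_0))$ defines a morphism $\cV\to\mathbf T$. The morphism
\[
j(\omega):=p^a\big(s(\omega)-s(\omega_0)\big)-\exp\big(p^a\iota(\omega-\omega_0)\big)
\]
is killed by $\HTlog$ and vanishes at $\omega_0$. It therefore maps the connected space $\cV^\circ$ to $\cB^\vee$.

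Any $C$-point of $\cV^\circ$ lies together with $\omega_0$ in a connected affinoid open of an affine line, contained in $\cV^\circ$. The restriction of $j$ to this affinoid extends to a morphism from a semistable formal model to $B^\vee$. The special fibre of this model is connected with rational components, so its image in the abelian variety $\overline B{}^\vee$ is a point. Hence $j$ sends all $C$-points to the residue polydisc of the origin, and by the maximum principle it factors through this polydisc. So $p^a(s-s(\omega_0))$ maps to $\mathbf T$, and therefore so does $s_0:=s-s(\omega_0)$.

\emph{Step 3: extension to $\cV$.} The coordinates of $s_0$ are functions on $\cV^\circ$ bounded by $1$. By the Riemann extension theorem \cite{Bar}, they extend to $\cV$. They are thus power series over $\O_C$ in the coordinates of $x:=\omega/(\rho z)$. Their constant terms lie in $\m$, since they vanish at $\omega_0$. So $s_0$ extends to a morphism $\cV\to\mathbf T$.

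By Step 1, both $s_0(g^*\omega)-g^*s_0(\omega)$ and $\HT(\log s_0(\omega))-\omega$ are independent of $\omega$. Hence $\Psi(x):=s_0(\rho zx)-s_0(0)$ is equivariant and satisfies $\HT(\log\Psi(x))=\rho zx$.
\end{proof}

\subsection{Fixed points modulo $p^N$}
The morphism $\Psi$ need not be a homomorphism. We now see that equivariance forces it to be close to one on the fixed locus of $M$.

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
Since $v(\rho z)<\frac2{p-1}$, we can choose $r$ with $2\beta>v(\rho z)$. Suppose that the stacks for the resulting $X$ and $n$ are isomorphic over $\cA_n^{<z}$, and let $\Psi$ be as in Proposition~\ref{p:section}.

We reduce $\Psi$ modulo $p^N$ and restrict it to the fixed points of the subgroup $M\subseteq G$. By \eqref{eq:coinv}, this gives a $\mathrm{GL}(M)$-equivariant morphism of functors on $\O_C/p^N$-algebras
\[
\Psi\colon\Hom(M,\omega_A\otimes\widehat{\mathbb G}_a)\to\Hom(M,H\otimes\widehat{\mathbb G}_m).
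\]
Let $m_1,m_2$ be the standard basis of $M$. As $p^N=0$ on the base, $\eta\mapsto(x,y):=(\eta(m_1),\eta(m_2))$ identifies the source with $(\omega_A\otimes\widehat{\mathbb G}_a)^2$. Let $f(x,y):=\Psi(\eta)(m_1)$. In terms of a basis of $H$, this is a tuple of power series over $\O_C/p^N$ with constant term $1$.

Equivariance says that $\Psi(\eta)(m)=f(\eta(m),\eta(m'))$ for every basis $(m,m')$ of $M$. We apply this to the bases $(m_1,(1+p^2)m_2)$, $(m_2,m_1)$ and $(m_1+m_2,m_2)$. Since $\Psi(\eta)$ is a homomorphism on $M$, we find
\begin{equation}\label{eq:functional}
f\big(x,(1+p^2)y\big)=f(x,y),\qquad f(x+y,y)=f(x,y)\,f(y,x).
\end{equation}

For $1\leq j\leq p^r$, we have $v((1+p^2)^j-1)\leq r+2=N-2$. By the first identity in \eqref{eq:functional}, the terms of $f$ of degree $j$ in $y$ are therefore divisible by $p^2$. The second identity now gives
\[
f(x+y,0)\equiv f(x,0)\,f(y,0)
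\]
modulo $p^2$ and terms of degree $>p^r$.

Choose $x_0\in\omega_A$ with $e(x_0)=1$. Let $\sum_jc_jt^j\in\O_C[[t]]$ be a lift of any coordinate of $f(tx_0,0)$. Then $c_ic_j\equiv\binom{i+j}{i}c_{i+j}\bmod p^2$ whenever $i+j\leq p^r$. For $0\leq i<r$, this implies
\[
c_{p^i}^{\,p}\equiv\frac{(p^{i+1})!}{((p^i)!)^p}\,c_{p^{i+1}}\mod p^2.
\]
The multinomial coefficient has valuation $1$, so
\[
p\,v(c_{p^i})\geq\min\big(2,\,1+v(c_{p^{i+1}})\big).
\]
Starting from $v(c_{p^r})\geq0$, descending induction on $i$ yields $v(c_1)\geq\beta$.

Thus the linear coefficient of $f(tx_0,0)$ lifts to an element $c\in H\otimes\O_C$ all of whose coordinates have valuation $\geq\beta$. The identity $\HT\circ d\Psi=\rho z$ gives $\HT(c)\equiv\rho z\,x_0\bmod p^N$, and hence
\[
e(\HT(c))\equiv\rho z\mod p^N.
\]
By Lemma~\ref{l:abelian}, the left hand side has valuation $\geq2\beta$. As $2\beta<N$, we conclude that $v(\rho z)\geq2\beta$. This contradicts the choice of $r$.
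\end{proof}

\end{document}
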